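\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\ph}{\varphi}
\newcommand*{\ttau}{\widetilde{\tau}}
\newcommand*{\tom}{\widetilde{\omega}}
\newcommand*{\amA}{X_1 \sqcup_A X_2}
\newcommand*{\hull}[1]{\langle #1\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Hess}{Hess}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Isothermal coordinates and gluing for two-dimensional\\ Lorentzian length spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

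\begin{document}
\maketitle

\begin{abstract}
We determine the local structure of Lorentzian surfaces with a one-sided synthetic curvature bound. A strongly causal, regular Lorentzian length space on a topological surface has such a bound if and only if it is locally isometric to a metric $-e^{2\ph}du\,dv$, with $\ph$ bounded but possibly discontinuous, whose Gaussian curvature satisfies the corresponding inequality as a measure. This is the Lorentzian counterpart of Reshetnyak's theorem on isothermal coordinates. We deduce that these spaces are locally limits of smooth spacetimes with the same bound, and that lower curvature bounds survive the gluing of surfaces along timelike boundaries. In every higher dimension, we show that the doubling theorem is false. \\

\emph{Keywords:} Lorentzian length spaces, timelike curvature bounds, isothermal coordinates, gluing constructions, doubling theorem \\

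\emph{MSC2020:} 53C23 (primary), 53C45, 53C50, 53B30, 51K10 (secondary)
\end{abstract}

\section{Introduction}
A Lorentzian length space, as defined by Kunzinger and S\"amann in \cite{KS18}, keeps only the topology, the causal relations and the time separation of a spacetime. As in Alexandrov geometry, curvature is bounded by comparing triangles with those in a plane of constant curvature. \\

Much of the work on these bounds belongs to one of two groups. The first develops comparison geometry from the axioms:
\begin{itemize}
\item[(i)] \cite{BKR24} proves the equivalence of many formulations of curvature bounds.
\item[(ii)] \cite{BNR25} and \cite{BHNR25} globalize upper and lower bounds, respectively.
\item[(iii)] \cite{BORS23} and \cite{BBC26} prove splitting theorems, and \cite{BaR26} studies spaces of directions.
\item[(iv)] \cite{BR25} proves a majorisation theorem, and \cite{RXZ26} relates non-positive curvature to a Ptolemy inequality.
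\end{itemize}
The second group constructs spaces to which the theory applies:
\begin{itemize}
\item[(i)] \cite{AGKS19} obtains curvature bounds for generalized cones over metric spaces.
\item[(ii)] \cite{BR24} introduces Lorentzian amalgamation and shows that gluing two smooth spacetimes along convex sets preserves upper bounds.
\item[(iii)] \cite{Rot22} gives conditions under which an amalgamation is a Lorentzian length space and inherits steps of the causal ladder.
\item[(iv)] \cite{BGG26} examines examples given by discontinuous conformal factors on Minkowski space.
\end{itemize}

These works leave two basic questions open. Which spaces satisfy a timelike curvature bound? And does gluing preserve lower bounds? In positive signature the first question has a complete answer for surfaces. By a theorem of Reshetnyak \cite{Res60}, building on the theory in \cite{AZ67}, a surface with a one-sided bound is locally isometric to $e^{2\ph}|dz|^2$, where the Laplacian of $\ph$ is a measure. The second question was answered affirmatively by Alexandrov for surfaces, by Perelman \cite{Per91} for doubles and by Petrunin \cite{Pet97} in general. \\

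We answer both questions for Lorentzian surfaces, and we show that the second has a negative answer in all higher dimensions. No differentiable structure or metric tensor is assumed. Our argument uses neither polyhedral approximation nor elliptic theory. The conformal structure comes from the causal order alone, through the classical radar coordinates of an observer. Triangle comparison then gives a sign to the logarithm of certain cross ratios of time separations, and this monotonicity produces both the conformal factor and its curvature measure. \\

Section 2 fixes the terminology. Section 3 constructs null coordinates and proves three comparison inequalities. Section 4 derives the structure theorem from them, and Section 5 treats gluing. The main results are the following. The term \emph{Lorentzian surface} (Definition \ref{def: surface}) covers every strongly causal, regular Lorentzian length space which is a topological $2$-manifold, and it also allows a timelike boundary.

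\begin{thm}[Isothermal coordinates]
\label{thm: main}
Let $X$ be a Lorentzian surface without boundary and let $K\in\R$. The following are equivalent.
\begin{itemize}
\item[(i)] $X$ has timelike curvature bounded below (respectively above) by $K$.
\item[(ii)] Every point has a causally convex open neighbourhood isometric to a rectangle $(0,r_1)\times(0,r_2)$ with the metric
\[
-e^{2\ph}du\,dv,\qquad \ph(u,v)=\mu\big((0,u]\times(0,v]\big),
\]
where $\mu$ is a finite signed measure with $4\mu\leq Ke^{2\ph}du\,dv$ (respectively $4\mu\geq Ke^{2\ph}du\,dv$).
\item[(iii)] Every point has a causally convex open neighbourhood which, as an ordered topological space, is a rectangle with the product order, and on which $\tau$ is the uniform limit of the time separations of smooth metrics $-e^{2\ph_k}du\,dv$ with Gaussian curvature at most $K$ (respectively at least $K$).
\end{itemize}
Moreover, every rectangle as in (ii) is a Lorentzian surface.
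\end{thm}

The inequalities in (ii) and (iii) look reversed only because of the sign convention of \cite{AB08,KS18}.

\begin{thm}[Gluing under lower bounds]
\label{thm: gluing}
Let $X_1$ and $X_2$ be Lorentzian surfaces with timelike curvature bounded below by $K$, and let $A_i$ be a union of components of $\partial X_i$. Let $X=\amA$ be an amalgamation along a map $f:A_1\to A_2$ which preserves $\leq$ in both directions and preserves the $\tau$-length of boundary arcs. Then $X$ is a Lorentzian surface with timelike curvature bounded below by $K$. In particular, this holds for the double of $X_1$.
\end{thm}

\begin{thm}[Failure of doubling in higher dimensions]
\label{thm: failure}
In every dimension $n+1\geq3$ there is a globally hyperbolic, regular Lorentzian length space which is a smooth manifold with timelike boundary and has timelike curvature bounded below by $0$, but whose double has no lower timelike curvature bound.
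\end{thm}

\section{Preliminaries}
We recall the notions needed below and refer to \cite{KS18,BKR24,BR24} for background. A Lorentzian pre-length space is a metric space $X$ with a preorder $\leq$, a transitive relation ${\ll}\subseteq{\leq}$ and a lower semi-continuous function $\tau:X\times X\to[0,\infty]$ which is positive exactly on $\ll$ and satisfies $\tau(x,z)\geq\tau(x,y)+\tau(y,z)$ for $x\leq y\leq z$. It is strongly causal if the diamonds $I(x,y)=\{z\mid x\ll z\ll y\}$ form a subbasis of the topology. In that case $\leq$ is antisymmetric and each point has arbitrarily small causally convex neighbourhoods. We write $J(x,y)=\{z\mid x\leq z\leq y\}$. Two points are \emph{null related} if they are causally but not timelike related; they may coincide. An isometry is a homeomorphism preserving $\tau$ and, in both directions, $\leq$. \\

Causal and timelike curves are continuous curves which are monotone for $\leq$ and $\ll$, respectively.\footnote{In \cite{KS18} they are locally Lipschitz. This makes no difference to regularity or curvature bounds: if Lipschitz geodesics exist, then finitely many points on a continuous geodesic also lie on a Lipschitz one.} The $\tau$-length $L_\tau(\gamma)$ is the infimum of $\sum\tau(\gamma(t_i),\gamma(t_{i+1}))$ over all partitions. A \emph{geodesic} $[x,y]$ is a causal curve from $x$ to $y$ of length $\tau(x,y)$. A space is \emph{regular} if geodesics between timelike related points are timelike, up to parametrization.

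\begin{defin}[Lorentzian surface]
\label{def: surface}
A Lorentzian surface is a strongly causal Lorentzian pre-length space $X$ which is a topological $2$-manifold, possibly with boundary, such that:
\begin{itemize}
\item[(i)] Every point lies in the interior of a timelike curve. For points of $\partial X$, this curve can be chosen in $\partial X$.
\item[(ii)] Every point has a causally convex open neighbourhood which is regular, on which $\leq$ is closed and $\tau$ is finite and continuous, and in which causally related points are joined by geodesics.
\end{itemize}
\end{defin}

A strongly causal, regular Lorentzian length space on a $2$-manifold without boundary has these properties by \cite[Lemmas 4.6 and 4.7]{Rot22}. \\

Let $M_K$ be the Lorentzian model plane of curvature $K$, with time separation $\bar\tau$. Let $\sn$ solve $\sn''=K\sn$ with $\sn(0)=0$ and $\sn'(0)=1$, and put
\[
\cs=\sn',\qquad S(r)=2\sn(r/2),\qquad T(r)=\frac{2\sn(r/2)}{\cs(r/2)} .
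\]
All lengths $r$ below satisfy $|K|r^2\leq1$, so size bounds hold automatically. In this range $S$ and $T$ are increasing, and
\begin{equation}
\label{eq: ST}
S^2=\frac{T^2}{1-KT^2/4},\qquad \log S(r)=\log r+O(r^2),\qquad \log T(r)=\log r+O(r^2).
\end{equation}
Put $E(p,q)=-\langle p-q,p-q\rangle$, computed in the flat ambient space of the quadric modelling $M_K$, or in $M_0$ itself. For causally related points at time separation $r$ we have $E=S(r)^2$. If $p$ and $q$ are reached from a common point by timelike geodesics of lengths $a$ and $b$ enclosing the hyperbolic angle $\omega$, then the law of cosines reads
\begin{equation}
\label{eq: cosines}
E(p,q)=\cs^2(a/2)\cs^2(b/2)\big(T(a)^2+T(b)^2\pm2T(a)T(b)\cosh\omega\big).
\end{equation}
The sign is $+$ if the two geodesics have opposite time orientations, and $-$ otherwise.

Suppose $x,y\in X$ are timelike related to $m$ and causally related to each other. Inserting the three time separations into \eqref{eq: cosines} defines the comparison angle $\tom_m(x,y)\geq0$. If $x$ and $y$ are null related, at time separations $a$ and $b$ from $m$, then
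\begin{equation}
\label{eq: null angle}
\tom_m(x,y)=|\log T(a)-\log T(b)|.
\end{equation}

\begin{defin}[Curvature bounds]
$X$ has timelike curvature bounded below (respectively above) by $K$ if it is covered by open sets $U$ with the following properties. On $U$ the function $\tau$ is finite and continuous, and timelike related points are joined by geodesics in $U$. For every timelike triangle in $U$ satisfying size bounds and all points $p,q$ on its sides, the corresponding points of the comparison triangle in $M_K$ satisfy $\tau(p,q)\leq\bar\tau(\bar p,\bar q)$ (respectively $\tau(p,q)\geq\bar\tau(\bar p,\bar q)$).
\end{defin}

We treat both bounds at once. Put $\eps=1$ for a lower bound and $\eps=-1$ for an upper bound, and write
\[
a\preceq b\quad:\iff\quad \eps a\leq\eps b .
\]
Triangle comparison thus reads $\tau(p,q)\preceq\bar\tau(\bar p,\bar q)$. We use the following published results.

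\begin{thm}[Known comparison results]
\label{thm: known}
\leavevmode
\begin{itemize}
\item[(i)] It suffices to verify triangle comparison when one point is a vertex and the other lies on the opposite side \cite[Proposition 3.3]{BKR24}.
\item[(ii)] A smooth, strongly causal two-dimensional spacetime with Gaussian curvature at most $K$ (at least $K$) has timelike curvature bounded below (above) by $K$ \cite{AB08}, \cite[Example 4.9]{KS18}.
\item[(iii)] In a globally hyperbolic spacetime with timelike curvature bounded below by $K$, consider any timelike triangle satisfying size bounds. Its angles at the past and future vertices are at least the comparison angles, and its angle at the middle vertex is at most the comparison angle \cite{BHNR25}; see also \cite{Har82}.
\item[(iv)] Suppose a globally hyperbolic spacetime has timelike curvature bounded above by $K$, and its maximizing timelike geodesics are unique and depend continuously on their endpoints. Then triangle comparison holds for all timelike triangles satisfying size bounds \cite{BNR25}.
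\end{itemize}
\end{thm}

All rectangles in the $(u,v)$-plane have sides parallel to the axes and carry the product order. Causal curves in them are parametrized by $u+v$, which makes them Lipschitz. For a bounded Borel function $\ph$ put
\[
L_\ph(\gamma)=\int e^{\ph(\gamma)}\sqrt{u'v'},
\]
and let $\tau_\ph$ be the supremum of $L_\ph$ over causal curves with given endpoints. The values of $\ph$ on a Lebesgue null set of coordinate lines do not affect $L_\ph$, because $u'=0$ almost everywhere on the preimage under $u$ of a null set, and likewise for $v$. For $R=[u,u']\times[v,v']$ we write $|R|$ for its Lebesgue measure and
\[
\Delta\ph(R)=\ph(u,v)+\ph(u',v')-\ph(u,v')-\ph(u',v).
\]
If $\ph$ is smooth, the Gaussian curvature of $-e^{2\ph}du\,dv$ is $4e^{-2\ph}\partial_u\partial_v\ph$.

\begin{defin}[Isothermal rectangle]
An isothermal rectangle is a rectangle $Q=(0,r_1)\times(0,r_2)$ with the time separation $\tau_\ph$, where $\ph(u,v)=\mu((0,u]\times(0,v])$ for a finite signed measure $\mu$ on $Q$. We say that it satisfies the curvature inequality if
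\begin{equation}
\label{eq: curvature}
4\mu\preceq Ke^{2\ph}du\,dv .
\end{equation}
\end{defin}

\begin{defin}[Amalgamation, \cite{BR24}]
Let $A_i\subseteq X_i$, $i=1,2$, be closed sets in which every point lies in the interior of a timelike curve contained in $A_i$. Let $f:A_1\to A_2$ be a locally bi-Lipschitz homeomorphism. The amalgamation $\amA$ is the quotient of $X_1\sqcup X_2$ by $a\sim f(a)$. A chain is a finite sequence in the quotient in which each point causally precedes the next within $X_1$ or within $X_2$. Its length is the sum of the corresponding time separations. Two points are causally related if a chain joins them, and $\ttau$ is the supremum of the lengths of such chains.
\end{defin}

This is a Lorentzian pre-length space by \cite{BR24}. The bi-Lipschitz condition only serves to metrize the quotient. The \emph{double} is the amalgamation of two copies of a space along the identity of its boundary.

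\section{Null charts and comparison inequalities}
The first step needs no curvature bound.

\begin{prop}[Null charts]
\label{prop: chart}
Every point $x$ of a Lorentzian surface has arbitrarily small causally convex open neighbourhoods $N$ with a homeomorphism $(u,v)$ onto an open square centred at $0$ or, if $x\in\partial X$, onto the half $\{u\leq v\}$ of such a square. In these coordinates $\leq$ is the product order, and $\ll$ means strict inequality in both coordinates.
\end{prop}

\begin{proof}
Let $\gamma$ be a short timelike arc with $\gamma(0)=x$, lying in $\partial X$ if $x$ does. By the Schoenflies theorem, $x$ has a small neighbourhood $V$ homeomorphic to the plane, or to a closed half-plane, in which $\gamma\cap V$ is a straight line, or the boundary line. We take $V$ inside a neighbourhood as in Definition \ref{def: surface}(ii). Choose $r>0$ with $J(\gamma(-r),\gamma(r))\subseteq V$ and let $D=I(\gamma(-r),\gamma(r))$. The radar times of $y\in D$ are
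\begin{align*}
t_-(y)&=\max\{s\mid\gamma(s)\leq y\}=\sup\{s\mid\gamma(s)\ll y\},\\
t_+(y)&=\min\{s\mid y\leq\gamma(s)\}=\inf\{s\mid y\ll\gamma(s)\}.
\end{align*}
They are continuous because $\leq$ is closed and $\ll$ is open. They are monotone for $\leq$ and strictly monotone for $\ll$. Also $t_-\leq t_+$, with equality exactly on $\gamma$. Define $\Phi=(t_-,t_+)$ on one closed side of $\gamma$, and $\Phi=(t_+,t_-)$ on the other side if there is one. We claim that
\begin{equation}
\label{eq: order}
y\leq z\iff\Phi(y)\leq\Phi(z).
\end{equation}

If $y$ and $z$ are on opposite sides, or one of them lies on $\gamma$, then every causal curve between them meets $\gamma$. Both statements in \eqref{eq: order} then say that $t_+(y)\leq t_-(z)$.

Let $y$ and $z$ lie on the same open side. Only ``$\Leftarrow$'' needs proof. Approximating $z$ from its timelike future, we may assume $t_\pm(y)<t_\pm(z)$. If $t_+(y)\leq t_-(z)$ we are done, so assume
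\[
t_-(y)<t_-(z)<t_+(y)<t_+(z).
\]
Let $\alpha_y$ be a causal curve from $\gamma(t_-(y))$ through $y$ to $\gamma(t_+(y))$. By the definition of $t_\pm$ it meets $\gamma$ only in these two points, so it stays on the closed side of $y$. Define $\alpha_z$ in the same way. These two paths in a half-plane have interlaced endpoints on its boundary, so they meet in a point $w$. Now $t_-(w)\geq t_-(z)>t_-(y)$, so $w$ comes after $y$ on $\alpha_y$. Similarly $t_+(w)\leq t_+(y)<t_+(z)$, so $w$ comes before $z$ on $\alpha_z$. Hence $y\leq w\leq z$.

By \eqref{eq: order}, the continuous map $\Phi$ is injective. By invariance of domain, applied to the topological double if $x\in\partial X$, it is an open embedding into the plane or the half-plane. Let $N$ be the preimage of a small square or half-square. It is causally convex by \eqref{eq: order}. If $y\ll z$, then both coordinates increase strictly, since $\ll$ is open. Conversely, if both increase strictly, then $y\leq z'$ for some $z'\ll z$ near $z$, and so $y\ll z$.
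\end{proof}

For the rest of this section, $N$ is a null chart in which triangle comparison holds and $|K|\tau^2\leq1$. Timelike geodesics in $N$ are graphs of strictly increasing continuous functions. Every statement below has a time-reversed version, and remains true when $u$ and $v$ are exchanged. We abbreviate $S(x,y)=S(\tau(x,y))$, and for $x\ll y$ we put
\[
\rho_x(y)=\log T(\tau(x,y)).
\]

\begin{lem}[Monotonicity for null related points]
\label{lem: monotone}
Let $y_1,y_2\gg x$ be null related. Let $z_i\neq x$ lie on a geodesic $[x,y_i]$, and suppose $z_1,z_2$ are null related. Then
\[
|\rho_x(y_1)-\rho_x(y_2)|\preceq|\rho_x(z_1)-\rho_x(z_2)|.
\]
Moreover, if $\eps=-1$, timelike geodesics are determined by their endpoints.
\end{lem}

\begin{proof}
Say $y_1\leq y_2$. Sliding $y_1$ slightly towards $x$ gives a timelike triangle. By continuity, $\tau\preceq\bar\tau$ therefore holds for points on the two geodesics, where the comparison points lie on a hinge in $M_K$ with angle $\omega=|\rho_x(y_1)-\rho_x(y_2)|$. By \eqref{eq: cosines}, points on the two legs of this hinge are timelike related exactly if their values of $\rho$ differ by more than $\omega$.

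Let $\eps=1$ and say $z_i\leq z_j$. Sliding $z_i$ slightly towards $x$ makes the two points timelike related, and hence also their comparison points. The claim follows in the limit. If $\eps=-1$, then $\bar z_1,\bar z_2$ are not timelike related, which is the claim.

Finally, let $\eps=-1$ and $y_1=y_2$, so that $\omega=0$. The two unit speed geodesics satisfy $\sigma_1(s)\ll\sigma_2(t)$ and $\sigma_2(s)\ll\sigma_1(t)$ for all $s<t$, so they coincide.
\end{proof}

The next statement is a form of Alexandrov's lemma.

\begin{lem}[Angles at an interior point]
\label{lem: alexandrov}
Let $m$ be an interior point of a timelike geodesic $[x,z]$, and let $p\gg m$ be causally related to $z$. Then
\begin{equation}
\label{eq: alexandrov}
\tom_m(z,p)\preceq\tom_m(x,p).
\end{equation}
If $p$ and $z$ are timelike related, then, without any curvature assumption, \eqref{eq: alexandrov} is equivalent to $\tau(m,p)\preceq\bar\tau(\bar m,\bar p)$ in the triangle with vertices $x,z,p$.
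\end{lem}

\begin{proof}
By moving $p$ slightly, it suffices to prove the equivalence. Take a comparison triangle $\hat x,\hat m,\hat p$ for $x,m,p$, and prolong $[\hat x,\hat m]$ by the length $\tau(m,z)$ to a point $\hat z$. Let $\hat\theta$ be its angle at $\hat x$, and let $\bar\theta=\tom_x(z,p)$. Applying \eqref{eq: cosines} twice at the lowest vertex gives
\[
\tau(m,p)\preceq\bar\tau(\bar m,\bar p)\iff\bar\theta\preceq\hat\theta\iff E(\hat z,\hat p)\preceq E(\bar z,\bar p).
\]
The angle at $\hat m$ between $\hat z$ and $\hat p$ is $\tom_m(x,p)$. By \eqref{eq: cosines} at $\hat m$, the last condition is \eqref{eq: alexandrov}.
\end{proof}

For non-positive curvature, the following is an instance of the Ptolemy inequality studied in \cite{RXZ26}. On a surface it holds in reverse for lower bounds, because the diagonals cross.

\begin{prop}[Null Ptolemy inequality]
\label{prop: ptolemy}
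Let $x\leq y\ll z\leq w$ with $v(x)=v(y)$ and $u(z)=u(w)$. Then
\[
S(x,z)\,S(y,w)\preceq S(x,w)\,S(y,z).
\]
\end{prop}

\begin{proof}
We may assume $x\neq y$ and $z\neq w$. View $[x,z]$ and $[y,w]$ as graphs over the $u$-axis. The first is above the second at $u(y)$ and below it at $u(z)$, so they have a common interior point $m$. Let $a,b,c,d$ be the values of $T$ at $\tau(x,m),\tau(y,m),\tau(m,z),\tau(m,w)$. Then $a\geq b$ and $d\geq c$, and \eqref{eq: null angle} gives $\tom_m(x,y)=\log(a/b)$ and $\tom_m(z,w)=\log(d/c)$.

Let $\lambda\geq1$ be the larger of $a/b$ and $d/c$ if $\eps=1$, and the smaller if $\eps=-1$. Lemma \ref{lem: alexandrov} and its time reverse, applied to both geodesics, give $\log\lambda\preceq\tom_m(x,w)$ and $\log\lambda\preceq\tom_m(y,z)$. Express all four quantities in the claim by \eqref{eq: cosines} at $m$. The factors $\cs^2$ cancel, and it remains to show
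\[
(a+c)^2(b+d)^2\preceq\big(a^2+d^2+ad(\lambda+\lambda^{-1})\big)\big(b^2+c^2+bc(\lambda+\lambda^{-1})\big).
\]
The right hand side is the product of the two positive numbers
\begin{align*}
(a+d\lambda)(b+c/\lambda)&=(a+c)(b+d)+(b\lambda-a)(d-c/\lambda),\\
(a+d/\lambda)(b+c\lambda)&=(a+c)(b+d)+(c\lambda-d)(a-b/\lambda).
\end{align*}
By the choice of $\lambda$, the last summand in each line is $\succeq0$.
\end{proof}

The next inequality corresponds to the sub- or superharmonicity of the logarithm of a distance function on a Riemannian surface.

\begin{prop}[Rectangle inequality]
\label{prop: rectangle}
Let $R\subseteq N$ be a rectangle with lowest corner $a$, highest corner $d$ and remaining corners $b,c$. For every $x\ll a$,
\[
\rho_x(a)+\rho_x(d)\preceq\rho_x(b)+\rho_x(c).
\]
\end{prop}

\begin{proof}
Write $\rho=\rho_x$. A geodesic from $x$ to a point of $R$ meets the lower edges $[a,b]\cup[a,c]$ in exactly one point, its entry point. By symmetry, we may assume that some geodesic $[x,d]$ enters at a point $m\in[a,b]$.

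Let $G_1$ be the set of points $e\in[c,d]$ reached from $x$ by a geodesic entering through $[a,c]$. Define $G_2$ in the same way with $[a,m]$. Both sets are closed, because a point $k$ with $x\leq k\leq e$ lies on a geodesic $[x,e]$ exactly if $\tau(x,k)+\tau(k,e)=\tau(x,e)$. They cover $[c,d]$: a geodesic $[x,e]$ entering between $m$ and $b$ meets $[m,d]$, and can then be rerouted through $m$. Since $c\in G_1$ and $d\in G_2$, there is a point $e\in G_1\cap G_2$. Let $k\in[a,c]$ and $n\in[a,m]$ be corresponding entry points. Lemma \ref{lem: monotone} yields
\begin{align*}
\rho(d)-\rho(b)&\preceq\rho(b)-\rho(m),\\
\rho(d)-\rho(e)&\preceq\rho(m)-\rho(n),\\
\rho(e)-\rho(c)&\preceq\rho(c)-\rho(k).
\end{align*}
Adding these gives $2\rho(d)+\rho(n)+\rho(k)\preceq2\rho(b)+2\rho(c)$. If $\eps=1$, we conclude by $\rho(n),\rho(k)\geq\rho(a)$. If $\eps=-1$, the geodesic $[x,e]$ is unique, so $k=n=a$.
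\end{proof}

Let $\sigma$ be a unit speed timelike geodesic from $p$ to $q$. For $y\in J(p,q)$, let $\bar u_y$ be the parameter at which $\sigma$ has the same $u$-coordinate as $y$. Define $\bar v_y$ analogously, and put $h_y=(\bar v_y-\bar u_y)/2$.

\begin{prop}[Radar comparison]
\label{prop: radar}
If $y\ll z$ lie in $J(p,q)$ on the same closed side of $\sigma$, then
\[
\frac{S(\bar u_z-\bar u_y)\,S(\bar v_z-\bar v_y)}{\cs(h_y)\cs(h_z)}\preceq S(y,z)^2 .
\]
\end{prop}

\begin{proof}
Say $h_y,h_z\geq0$. Put $x=\sigma(\bar u_y)$, $m=\sigma(\bar u_z)$ and $w=\sigma(\bar v_z)$, and let $\ell=\tau(x,w)$. Both $m$ and $w$ are null related to $z$. Lemma \ref{lem: monotone} gives $\rho_x(w)-\rho_x(z)\preceq\rho_x(z)-\rho_x(m)$, that is,
\[
T(\bar u_z-\bar u_y)\,T(\ell)\preceq T(\tau(x,z))^2 .
\]
By \eqref{eq: ST} and the addition formula for $\cs$, this is the first of the inequalities
\[
\frac{S(\bar u_z-\bar u_y)S(\ell)}{\cs(h_z)}\preceq S(x,z)^2,\qquad
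\frac{S(\bar v_z-\bar v_y)S(\ell)}{\cs(h_y)}\preceq S(y,w)^2 .
\]
The second is its time reverse. Multiply the two and apply Proposition \ref{prop: ptolemy} to $x,y,z,w$.
\end{proof}

\section{Isothermal coordinates}
We construct the conformal factor separately on each side of a timelike curve. The same construction then serves for both the structure theorem and the gluing theorem.

\begin{defin}[Half-diamond]
Let $N$ be as in Section 3, and let $\beta:[0,r]\to N$ be a timelike curve. Suppose that either $N$ is a full square and $\beta$ is a geodesic, or $\eps=1$ and $\beta$ lies in $\partial X$. Reparametrize $u$ and $v$ so that $\beta(s)=(s,s)$. We call $H=\{0\leq u\leq v\leq r\}$ a half-diamond with base $\beta$.
\end{defin}

Any two causally related points of $H$ are joined by a geodesic in $H$. For a boundary base this is clear. For a geodesic base, an excursion outside $H$ can be replaced by a piece of $\beta$. \\

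From now on $I$ and $J$ denote non-degenerate compact subintervals of $[0,r]$. We write $I\leq J$ if $\min I\leq\min J$ and $\max I\leq\max J$. The smallest interval containing both is $\hull{I,J}$, and $I\to u$ means that both endpoints of $I$ tend to $u$. For $I=[u,u']\leq J=[v,v']$ put
\[
\tau(I,J)=\tau\big((u,v),(u',v')\big),\qquad
\psi(I,J)=\log\frac{\tau(I,J)}{\sqrt{\tau(I,I)\,\tau(J,J)}} .
\]
The letter $C$ denotes constants which do not depend on the intervals.

\begin{lem}[Cross ratio inequalities]
For $I\leq I'\leq J\leq J'$ we have
\begin{align}
\eps\big(\psi(I,J)+\psi(I',J')-\psi(I,J')-\psi(I',J)\big)&\leq C\,\tau(\hull{I,I'},\hull{J,J'})^2, \label{eq: cross}\\
\eps\psi(I,J)&\geq-C\,\tau(\hull{I,J},\hull{I,J})^2. \label{eq: base}
\end{align}
\end{lem}

\begin{proof}
In \eqref{eq: cross} we may replace $\psi$ by $\log\tau$. Pass from $I$ to $I'$ via $\hull{I,I'}$, and from $J$ to $J'$ via $\hull{J,J'}$. Each step moves one endpoint, and the expression splits into four expressions of the same form. In two of them, one argument of $\tau$ is fixed and the other runs through the corners of a rectangle in $H$. These are covered by Proposition \ref{prop: rectangle} and its time reverse. In the other two, one argument moves in the $u$-direction and the other in the $v$-direction. These are covered by Proposition \ref{prop: ptolemy}. So each of the four expressions is $\preceq0$ once $\tau$ is replaced by $T(\tau)$ or $S(\tau)$. All time separations involved are at most $\tau(\hull{I,I'},\hull{J,J'})$, so \eqref{eq: ST} gives \eqref{eq: cross}.

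For \eqref{eq: base}, write $I=[u,u']$ and $J=[v,v']$. Let $\sigma$ be a geodesic in $H$ from $\beta(u)$ to $\beta(v')$, taken along $\beta$ if the base is a geodesic. The points $y=(u,v)$ and $z=(u',v')$ lie on the same closed side of $\sigma$. The point of $\sigma$ with first coordinate $u'$ is in the causal future of $\beta(u')$, so $\bar u_z-\bar u_y\geq\tau(I,I)$. Likewise $\bar v_z-\bar v_y\geq\tau(J,J)$. Both are equalities for a geodesic base, and in particular if $\eps=-1$. Now apply Proposition \ref{prop: radar}, together with \eqref{eq: ST} and $\log\cs(h)=O(h^2)$.
\end{proof}

\begin{prop}[The conformal factor]
\label{prop: factor}
The base of a half-diamond $H$ can be parametrized by $\tau$-length. In the resulting coordinates there is a countable set $Z$ with the following property. Call points and rectangles generic if their coordinates lie in $(0,r)\setminus Z$. There is a continuous function $\ph$ on the generic points of $H$ such that, over every compact interval $W\subseteq(0,r)$ and with $C$ depending on $W$:
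\begin{itemize}
\item[(i)] For $I\leq J$, the quotient $\tau(I,J)^2/(|I||J|)$ lies in $[C^{-1},C]$. It tends to $e^{2\ph(u,v)}$ as $I\to u$ and $J\to v$, whenever $(u,v)$ is generic.
\item[(ii)] $\ph(s,s)=0$ and $\eps\ph(u,v)\geq-C(v-u)^2$. Also $\eps\Delta\ph(R)\leq C|R|$ for generic rectangles $R\subseteq H$.
\item[(iii)] If $R\subseteq H\setminus\beta$ is a generic rectangle and $L$ is the time separation of its lowest and highest corners, then $\Delta\ph(R)\preceq2\log\cs(L/2)$.
\item[(iv)] $L_\tau(\gamma)=L_\ph(\gamma)$ for every causal curve $\gamma$ in $H$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $W$, and intervals $I_-$ and $J_+$ in $(0,r)$ lying to the left and to the right of $W$. Put $a(I)=\eps\psi(I,J_+)$. Let $I\leq I'\leq J\leq J_+$. Apply \eqref{eq: cross} to $I,I',I',J$, and use $\psi(I',I')=0$ together with \eqref{eq: base} for $\psi(I,I')$. Then apply \eqref{eq: cross} to $I,I',J,J_+$. This gives
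\begin{equation}
\label{eq: increments}
-\kappa\leq\eps\big(\psi(I,J)-\psi(I',J)\big)\leq a(I)-a(I')+\kappa,\qquad \kappa=C\,\tau(\hull{I,I'},\hull{I,J_+})^2 .
\end{equation}
The time reverse of \eqref{eq: increments} controls the increments in the second argument by those of $b(J)=\eps\psi(I_-,J)$. \\

\emph{Step 1: bounds.} For $I\leq J$ in $W$, the left inequality in \eqref{eq: increments}, its time reverse and \eqref{eq: base} give
\[
-C\leq\eps\psi(I,J)\leq\eps\psi(I_-,J_+)+C .
\]
So $\psi$ is bounded over $W$. For $I\subseteq W$, let $M(I)$ be the supremum of $\psi$ over pairs of subintervals of $I$. Join the endpoints of $\beta|_I$ by a geodesic in $H$ and partition it. The pieces project to intervals $I_k\leq J_k$, and each of these two families partitions $I$. By the Cauchy--Schwarz inequality,
\[
\tau(I,I)=\sum_k\tau(I_k,J_k)\leq e^{M(I)}\Big(\sum_k\tau(I_k,I_k)\Big)^{1/2}\Big(\sum_k\tau(J_k,J_k)\Big)^{1/2}.
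\]
Both families can be made to refine any given partition of $I$. Therefore
\begin{equation}
\label{eq: base length}
L_\tau(\beta|_I)\leq\tau(I,I)\leq e^{M(I)}L_\tau(\beta|_I).
\end{equation}
Since $W$ was arbitrary, $\tau$-length along $\beta$ is continuous and strictly increasing. We use it as parameter from now on. Then \eqref{eq: base length} and the boundedness of $\psi$ give the bounds in (i). \\

\emph{Step 2: convergence.} By Step 1, applied to a larger interval, $\kappa\leq C|\hull{I,I'}|$ for $I,I'\subseteq W$. Taking $J=J_+$ in \eqref{eq: increments}, we get for $u<u'$ in the interior of $W$
\[
\liminf_{I\to u}a(I)-Cu\geq\limsup_{I\to u'}a(I)-Cu' .
\]
Hence $\lim_{I\to u}a(I)$ exists for all but countably many $u$, and the same holds for $b$. Let $Z$ collect the exceptional values for a sequence of intervals $W$ exhausting $(0,r)$.

Let $(u,v)$ be generic, and let $I_1\leq J_1$ and $I_2\leq J_2$ be two pairs close to $(u,v)$. Choose $I_0\leq I_1,I_2$ close to $u$, and $J_0\geq J_1,J_2$ close to $v$. By \eqref{eq: increments} and its time reverse, both $\psi(I_i,J_i)$ are close to $\psi(I_0,J_0)$. Thus
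\[
\ph(u,v)=\lim_{I\to u,\;J\to v}\psi(I,J)
\]
exists, and as a limit of this kind it is continuous on the generic points. Since $\psi(I,I)=0$, we have $\ph(s,s)=0$, and so $M(I)\to0$ as $I\to s\notin Z$. With \eqref{eq: base length} this completes (i). Passing to the limit in \eqref{eq: base} and \eqref{eq: cross} gives the rest of (ii). \\

\emph{Step 3: the sharp inequality.} Let $\sigma:[0,L]\to R$ be a geodesic from the lowest to the highest corner. Let $I\times J$ and $I'\times J'$ be the rectangles spanned by $\sigma|_{[0,\delta]}$ and $\sigma|_{[L-\delta,L]}$. Then $\tau(I,J)=\tau(I',J')=\delta$. By Proposition \ref{prop: radar}, both $S(\tau(I,J'))$ and $S(\tau(I',J))$ are $\succeq S(\delta)/\cs((L-\delta)/2)$. So (i) gives
\[
\Delta\ph(R)=\lim_{\delta\to0}\log\frac{\tau(I,J)\,\tau(I',J')}{\tau(I,J')\,\tau(I',J)}\preceq2\log\cs(L/2).
\]

\emph{Step 4: lengths.} Take partitions of $\gamma$ with mesh tending to zero whose sums tend to $L_\tau(\gamma)$. Each sum is the integral of the step function with values $\tau(\gamma(t_i),\gamma(t_{i+1}))/(t_{i+1}-t_i)$. By (i), these functions are uniformly bounded, and they converge to $e^\ph\sqrt{u'v'}$ wherever $\gamma$ is differentiable and generic. At almost every other parameter $u'v'=0$, and there they converge to zero. Dominated convergence gives (iv).
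\end{proof}

\begin{prop}[Joining two half-diamonds]
\label{prop: join}
Let $H_1,H_2$ be half-diamonds for the same $K$ and $\eps$, with bases parametrized by $\tau$-length on $[0,r]$. Place them in $[0,r]^2$ as $\{u\leq v\}$ and $\{u\geq v\}$. Let $\ttau$ be the supremum of the lengths of chains with steps in $H_1$ or $H_2$. Then every point of $(0,r)^2$ lies in an open rectangle which, with $\ttau$, is isometric to an isothermal rectangle satisfying \eqref{eq: curvature}.
\end{prop}

\begin{proof}
The two functions from Proposition \ref{prop: factor} vanish on the diagonal. They combine to a bounded continuous function $\ph$ on the generic points of a generic square $W^2$ around the given point. We put $\ph=0$ elsewhere.

We first show $\ttau=\tau_\ph$. Each step of a chain is realized by a geodesic in one half, so $\ttau\leq\tau_\ph$ by Proposition \ref{prop: factor}(iv). Conversely, let $\gamma$ be a causal curve. Its part off the diagonal consists of countably many arcs, each lying in one half. Keep finitely many of them, including those which contain an endpoint of $\gamma$. The $L_\ph$-length of a kept arc is at most the time separation of its ends. Each remaining stretch runs from some $(s,s)$ to some $(s',s')$, and the time separation of these points in $H_1$ is at least
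\[
s'-s=\tfrac12\int(u'+v')\geq\int\sqrt{u'v'} .
\]
As $\ph=0$ on the diagonal, the last integral differs from the $L_\ph$-length of the stretch by at most $C$ times the parameter length of the discarded arcs in it. The total error can be made arbitrarily small, so $\tau_\ph\leq\ttau$.

Next, $\eps\Delta\ph(R)\leq C|R|$ holds for every generic rectangle in $W^2$. Indeed, $R$ can be cut into rectangles lying in one half and at most one square $[s,s']^2$. For the square, $\Delta\ph=-\ph(s,s')-\ph(s',s)$. So Proposition \ref{prop: factor}(ii) applies to all pieces. The additive function $C|R|-\eps\Delta\ph(R)$ is thus non-negative, and it is continuous in the generic corners. It is therefore given by a finite Lebesgue--Stieltjes measure which does not charge generic lines. We obtain a finite signed measure $\mu$ with
\[
\mu(R)=\Delta\ph(R)\ \text{ for generic }R,\qquad \eps\mu\leq C\,du\,dv .
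\]
In particular, the singular part of $\mu$ is $\preceq0$. Now shrink generic squares $R$ to their common centre, a generic point off the diagonal. We have $2\log\cs(L/2)=KL^2/4+O(L^4)$ and $L^2/|R|\to e^{2\ph}$. By Proposition \ref{prop: factor}(iii) and Lebesgue's differentiation theorem, the density of $\mu$ is $\preceq Ke^{2\ph}/4$ almost everywhere. This proves \eqref{eq: curvature}.

Finally, let $s_0=\min W$. At generic points,
\[
\ph(u,v)=\ph(u,s_0)+\ph(s_0,v)+\mu\big((s_0,u]\times(s_0,v]\big).
\]
The bi-Lipschitz substitution $dU=e^{2\ph(u,s_0)}du$, $dV=e^{2\ph(s_0,v)}dv$ removes the first two terms. It preserves lengths and the inequality \eqref{eq: curvature}.
\end{proof}

We now turn to the converse direction.

\begin{lem}[Isothermal rectangles are Lorentzian surfaces]
\label{lem: rectangle surface}
Every isothermal rectangle $Q$ is a Lorentzian surface. If $\ph^k$ is the mollification of $\ph$ at scale $1/k$, then $L_{\ph^k}\to L_\ph$ uniformly on the causal curves in any compact rectangle $P\subseteq Q$.
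\end{lem}

\begin{proof}
Let $a_k(u)$ be the $|\mu|$-measure of the closed vertical strip of half-width $1/k$ around $u$, and define $b_k(v)$ analogously. These functions are uniformly bounded and tend to zero outside a countable set. On $P$ we have $|\ph^k-\ph|\leq a_k(u)+b_k(v)$. By the Cauchy--Schwarz inequality,
\[
|L_{\ph^k}(\gamma)-L_\ph(\gamma)|\leq C\int\big(a_k(u)+b_k(v)\big)\sqrt{u'v'}\leq C\big(\|a_k\|_{L^2}+\|b_k\|_{L^2}\big)\to0 .
\]
Thus $\tau_\ph$ is continuous and $L_\ph$ is upper semi-continuous, as these properties hold for smooth metrics. Maximizing curves exist by the Arzel\`a--Ascoli theorem, and they are geodesics of $\tau_\ph$. Since $\ph$ is bounded, $\tau_\ph(x,y)^2$ is comparable to the Lebesgue measure of $J(x,y)$. This identifies $\ll$, and only regularity remains to be checked.

Suppose a geodesic from $x$ to $z\gg x$ contains a maximal non-trivial segment from $p$ to $q$ on which, say, $u$ is constant. Up to time reversal, $u(q)<u(z)$. Let $q'$ be a later point of the geodesic tending to $q$. Then $\tau_\ph(p,q')=\tau_\ph(q,q')$, while $|J(q,q')|/|J(p,q')|\to0$. This is a contradiction.
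\end{proof}

\begin{prop}[Smoothing]
\label{prop: smoothing}
Let $Q$ be an isothermal rectangle satisfying \eqref{eq: curvature}. On a small rectangle around any point, $\tau_\ph$ is the uniform limit of functions $\tau_{\ph_k}$, where $\ph_k$ is smooth and $4\partial_u\partial_v\ph_k\preceq Ke^{2\ph_k}$.
\end{prop}

\begin{proof}
Let $\Lambda=\sup|\ph|$. Choose a compact rectangle $P$ around the point, with lowest corner $(u_0,v_0)$, such that $|K|e^{2\Lambda+4}|P|\leq1$. On $Q$ define
\[
w(u,v)=\frac K4\int_{u_0}^u\int_{v_0}^ve^{2\ph},\qquad F=\ph-w .
\]
Then $\partial_u\partial_vF\preceq0$ as a distribution. The mollifications $F_k$ satisfy the same inequality, and $|F_k|\leq\Lambda+1$ on $P$ for large $k$. The map
\[
\chi\mapsto\frac K4\int_{u_0}^u\int_{v_0}^ve^{2F_k+2\chi}
\]
is a $\frac12$-contraction of the closed unit ball of $C(P)$. Its fixed point $w_k$ is smooth, by repeated differentiation of the equation. Hence $\ph_k=F_k+w_k$ is smooth, and
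\[
4\partial_u\partial_v\ph_k-Ke^{2\ph_k}=4\partial_u\partial_vF_k\preceq0 .
\]
The function $w$ solves the same fixed point equation with $F$ in place of $F_k$. So $\|w_k-w\|_\infty\leq C\|F_k-F\|_{L^1(P)}\to0$. As $w$ is continuous, $\ph_k-\ph^k\to0$ uniformly on $P$, and Lemma \ref{lem: rectangle surface} gives the claim.
\end{proof}

\begin{prop}[Passing to the limit]
\label{prop: limit}
Let an open rectangle with the product order be a Lorentzian surface. Suppose its time separation $\tau$ is the uniform limit of $\tau_k=\tau_{\ph_k}$, where $\ph_k$ is smooth and $4\partial_u\partial_v\ph_k\preceq Ke^{2\ph_k}$. Then it has timelike curvature bounded below by $K$ if $\eps=1$, and above by $K$ if $\eps=-1$.
\end{prop}

\begin{proof}
After shrinking the rectangle, $|K|\tau_k^2\leq1$ for large $k$. The metrics $g_k=-e^{2\ph_k}du\,dv$ are globally hyperbolic and have the same relations $\leq$ and $\ll$ as the limit. Consider a timelike triangle for $\tau$, a vertex $p$, and an interior point $m$ of the opposite side $[x,z]$. By Theorem \ref{thm: known}(i) and time reversal, it suffices to show $\tau(m,p)\preceq\bar\tau(\bar m,\bar p)$.

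Let $\eps=1$. We may assume $m\ll p$. Join $m$ to $x,z,p$ by maximizers of $g_k$, and denote the angles between them by $\omega_k$. By Theorem \ref{thm: known}(ii) and (iii), the comparison angles for $\tau_k$ satisfy
\[
\tom^k_m(z,p)\leq\omega_k(z,p)\leq\omega_k(z,x)+\omega_k(x,p)\leq\tom^k_m(x,z)+\tom^k_m(x,p).
\]
Since $\tom^k_m(x,z)\to0$, we obtain \eqref{eq: alexandrov}. The equivalence in Lemma \ref{lem: alexandrov} gives the claim.

Let $\eps=-1$. We check that timelike maximizers of $g_k$ are unique. Fix $a\ll b$. Each future timelike direction at $a$ determines a solution of the geodesic equation, which leaves $J(a,b)$ at one point of the arc formed by the two upper edges. This exit point depends continuously on the direction. The Gaussian curvature is at least $K$ and $|K|\tau_k^2\leq1$, so Sturm comparison excludes conjugate points. The exit map is therefore locally injective. Being a continuous map from an interval to an arc, it is injective. So only one maximizer reaches $b$. Uniqueness implies continuous dependence on the endpoints, and Theorem \ref{thm: known}(iv) applies.

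Let $\sigma_k$ be the unit speed $g_k$-maximizer from $x$ to $z$. Fix a small $\delta>0$ and put $m_k=\sigma_k(\tau(x,m)+\delta)$. The comparison triangles of $x,m,z$ for $\tau_k$ converge to a segment, so triangle comparison gives $m\ll m_k$ for large $k$. Hence $\tau_k(m,p)\geq\tau_k(m_k,p)$. Bound the right hand side from below by comparison in the $g_k$-triangle with vertices $x,z,p$. Letting $k\to\infty$ and then $\delta\to0$ yields $\tau(m,p)\geq\bar\tau(\bar m,\bar p)$.
\end{proof}

These propositions combine to give the structure theorem.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Assume (i) and let $x\in X$. Choose a null chart around $x$ as in Section 3, points $p\ll x\ll q$ in it, and a geodesic $\beta$ from $p$ to $q$. The geodesic need not pass through $x$. It divides the rectangle $J(p,q)$ into two half-diamonds. On this rectangle $\tau$ equals the function $\ttau$ of Proposition \ref{prop: join}. Indeed, $\ttau\leq\tau$ by the reverse triangle inequality, and equality is attained by a chain with at most two steps, because a geodesic between different halves meets $\beta$. So Proposition \ref{prop: join} gives (ii).

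The implications (ii)$\Rightarrow$(iii) and (iii)$\Rightarrow$(i) are Propositions \ref{prop: smoothing} and \ref{prop: limit}. The last statement is Lemma \ref{lem: rectangle surface}.
\end{proof}

\begin{cor}[Area and curvature]
\label{cor: measures}
Consider Lorentzian surfaces without boundary which have a one-sided timelike curvature bound.
\begin{itemize}
\item[(i)] The area measure $\frac12e^{2\ph}du\,dv$ and the curvature measure $2\mu$ do not depend on the isothermal chart.
\item[(ii)] A homeomorphism between two such surfaces which preserves area and, in both directions, $\leq$ is a local isometry.
\end{itemize}
\end{cor}

\begin{proof}
Write a change of charts, or a map as in (ii), in isothermal charts with conformal factors $\ph$ and $\hat\ph$. It maps a small closed rectangle onto a rectangle, and lower edges to lower edges. Each point is the least upper bound of its projections to these edges. So, up to exchanging the coordinates, the map has the form $(U(u),V(v))$. Both $\tau(x,y)^2$ and the area of $J(x,y)$ are comparable to $|J(x,y)|$, so $U$ and $V$ are bi-Lipschitz. Outside a null set of coordinate lines, $U$ and $V$ are differentiable and both conformal factors are continuous. Shrinking rectangles to such a point gives, in either case,
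\[
e^{2\ph(u,v)}=e^{2\hat\ph(U(u),V(v))}\,U'(u)\,V'(v).
\]
Hence lengths and areas agree, and $\Delta\ph$ and $\Delta\hat\ph$ agree on almost all corresponding rectangles.
\end{proof}

\begin{ex}[Cone points]
Let $\mu$ be a point mass of weight $c\neq0$. Then $\ph=c$ in the causal future of one point and $\ph=0$ elsewhere. Piecewise constant factors of this kind appear in \cite{BGG26}. By Theorem \ref{thm: main}, this surface has timelike curvature bounded below by $0$ if $c<0$, and above by $0$ if $c>0$. By Corollary \ref{cor: measures}, the conformal factor is discontinuous in every isothermal chart around the point. So $\ph$ cannot be taken continuous in Theorem \ref{thm: main}.
\end{ex}

\section{Gluing and lower curvature bounds}
In Theorem \ref{thm: gluing}, the curvature bound is also required at boundary points. No separate convexity assumption is made. Unlike in \cite{Rot22}, the map $f$ need not preserve $\tau$.

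\begin{proof}[Proof of Theorem \ref{thm: gluing}]
Since $f$ preserves $\leq$ in both directions, a chain between two points of $X_i$ forces them to be causally related in $X_i$, as in \cite[Lemma 3.3]{Rot22}. So the causal diamond in $X$ of two points of $X_i$ meets $X_i$ in their original diamond. In particular, a causally convex open subset of $X_i$ which avoids $A_i$ is causally convex in $X$, and $\ttau=\tau$ on it. All required properties therefore hold away from the seam.

Let $a\in A_1$. Choose a short timelike arc $\beta$ in $A_1$ with $a$ in its interior. Then $\beta$ and $f\circ\beta$ are the bases of half-diamonds $H_1\subseteq X_1$ and $H_2\subseteq X_2$. By assumption, $f$ respects their parametrizations by $\tau$-length. By the first paragraph, $H_1\cup H_2$ is the causal diamond in $X$ of the endpoints of $\beta$. It is a neighbourhood of $a$, and chains between its points stay inside it.

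Identify this diamond with a square as in Proposition \ref{prop: join}. Its causal relation is the product order, because an increasing segment between different halves meets the diagonal. By that proposition, $a$ has a causally convex open neighbourhood isometric to an isothermal rectangle satisfying \eqref{eq: curvature} with $\eps=1$. The diamonds of this rectangle are diamonds of $X$, so $X$ is strongly causal. Lemma \ref{lem: rectangle surface} and Theorem \ref{thm: main} give the remaining axioms and the curvature bound at $a$.
\end{proof}

The boundary of a surface has only a timelike direction. In higher dimensions the boundary also has spacelike directions, and it may be concave along these without affecting any timelike triangle. The following construction exploits this.

\begin{proof}[Proof of Theorem \ref{thm: failure}]
Equip
\[
Y=\{(t,x)\in\R\times\R^n\mid|x|^2-t^2\geq1\}
\]
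with the causal relations and the time separation of Minkowski space. Its boundary is de Sitter space, which is timelike. The function $|x|^2-t^2$ is concave along causal lines, so $Y$ contains the segment between any two causally related points of $Y$. Hence $Y$ is a globally hyperbolic, regular Lorentzian length space. Its timelike triangles are isometric to their comparison triangles in $M_0$, so its timelike curvature is bounded below by $0$.

On each copy of $Y$ in the double, $\ttau=\tau$ by \cite[Proposition 2.11]{Rot22}. For small $\delta>0$, take $p=(-2\delta,(1+\delta)e_1)$ in the first copy and $z_0=(2\delta,(1+\delta)e_1)$ in the second. By the same proposition, for $z$ near $z_0$,
\[
h(z):=\ttau(p,z)=\max\{\tau(p,a)+\tau(a,z)\mid a\in\partial Y,\ p\leq a\leq z\}.
\]
After rescaling by $1/\delta$ around $a_0=(0,e_1)$, the boundary converges smoothly to a hyperplane. For the hyperplane the maximum is unique and non-degenerate. So the same is true for small $\delta$, and $h$ is smooth near $z_0$. By symmetry the maximum for $z_0$ is attained at $a_0$, and $L:=h(z_0)=2\sqrt3\,\delta$. The gradient of $h$ has constant norm and is parallel at $z_0$ to $\xi=(2,e_1)$. Thus $\Hess h(\xi,\cdot)=0$ at $z_0$.

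For $z=z_0+ye_2$, reflection symmetry shows that the maximum point has $e_2$-component $\eta=O(y)$, time component $O(y^2)$, and no components along $e_3,\ldots,e_n$. Its $e_1$-component is then $1-\eta^2/2+o(y^2)$. Expanding both time separations gives
\[
h(z_0+ye_2)=L-\frac1L\min_\eta\big((1+2\delta)\eta^2+(y-\eta)^2\big)+o(y^2)=L-\frac{1+2\delta}{2+2\delta}\,\frac{y^2}{L}+o(y^2).
\]
The vector $\zeta=\xi+e_2$ is timelike, with $-\langle\zeta,\zeta\rangle=2$. Along the geodesic $s\mapsto z_0+s\zeta$ we find at $s=0$
\[
h'=\sqrt3,\qquad h''=\Hess h(e_2,e_2)=-\frac{1+2\delta}{1+\delta}\,\frac1L .
\]

Suppose the double has timelike curvature bounded below by $K$ near $a_0$. In $M_K$, the time separation $\bar h$ from a point to a timelike geodesic of this speed satisfies
\[
\bar h''=-\frac{\cs(\bar h)}{\sn(\bar h)}\big((\bar h')^2-2\big).
\]
Apply triangle comparison to the vertices $p$ and $z_0\pm s\zeta$, and let $s\to0$. We obtain
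\[
h''\geq-\frac{\cs(L)}{\sn(L)}=-\frac{1+O(\delta^2)}{L} .
\]
Since $(1+2\delta)/(1+\delta)=1+\delta+O(\delta^2)$, this is false for small $\delta$.
\end{proof}

\section{Outlook on remaining questions}
We end with three problems which are not settled here.

\subsection*{Bounded integral curvature}
Lemma \ref{lem: rectangle surface} holds for every finite signed measure $\mu$. These surfaces are natural candidates for a Lorentzian version of the class studied in \cite{AZ67}. Our proof uses the sign of the cross ratios, so it does not characterize this larger class in terms of triangles.

\subsection*{Global smoothing}
Proposition \ref{prop: smoothing} is local. We have not shown that a whole globally hyperbolic surface is a limit of smooth spacetimes with the same curvature bound.

\subsection*{Gluing in higher dimensions}
By Theorem \ref{thm: failure}, a gluing theorem for lower bounds in dimension at least three needs an additional hypothesis on the boundary. The example suggests convexity in spacelike directions. It remains to express such a condition through $\tau$ alone and to prove that it is sufficient.

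\end{document}
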